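# Commutators in real semisimple Lie algebras and Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the single-commutator problem over the real numbers, for both Lie algebras and Lie groups. A real simple Lie algebra contains an element that is not a bracket if and only if it is Hermitian and not of tube type, and we determine all such elements. This answers a question of Hofmann–Morris and Bergman–Nahlus. Every connected semisimple Lie group with trivial centre is the square of one conjugacy class. In particular, all its elements are commutators, as Đoković conjectured in 1986. Finally, we determine all connected semisimple Lie groups, linear or not, in which every element is a commutator.

## 1. Introduction

All Lie algebras are finite-dimensional. A *bracket* is an element of the form $[x,y]$. It is *regular* if $x$ can be chosen regular semisimple.

### Previous results

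Brown [Br] proved that every element of a split simple Lie algebra over an infinite field is a bracket. Bergman and Nahlus [BN, Theorem 26] proved that sums of two brackets suffice in every simple Lie algebra over an infinite field of characteristic not 2 or 3. They asked whether one bracket always suffices [BN, Question 39]. Hofmann and Morris had asked this over $\mathbb R$ [HM, pp. 652–653].

Jang [Ja] recently found a non-commutator of reduced trace zero in a division algebra of degree 4. This gives a negative answer over an iterated Laurent series field containing $\sqrt{-1}$. The real case remained open; see [KMR]. The answer is positive for compact algebras [HM, Appendix 3]. Akhiezer [Ak] proved it positive for all real simple algebras except possibly
$$\mathfrak{su}(p,q)\ (p+q\ge3),\qquad \mathfrak{so}(p,p+2)\ (p\text{ odd}),\qquad \mathfrak{so}^*(4n+2),\qquad \mathfrak e_{6(-14)}.\tag{1}$$
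Malkoun and Nahlus [MN, §5] conjectured that every element of every real semisimple Lie algebra is a regular bracket.

For groups, Đoković [Đo] conjectured the real analogue of Ore's conjecture: every element of a connected simple Lie group with trivial centre is a commutator. He obtained partial results, and showed under mild hypotheses that two commutators suffice. The conjecture is known for compact groups [Go], complex groups [PW] and split groups [EG]. It was proved for $\mathrm{PU}(2,1)$ by Paupert and Will [PaW], and in 2026 for $\mathrm{PU}(n,1)$ by Wang and Yang [WY].

### New results

The Hermitian simple Lie algebras that are not of tube type are
$$\mathfrak{su}(p,q)\ (p>q\ge1),\qquad \mathfrak{so}^*(4n+2)\ (n\ge1),\qquad \mathfrak e_{6(-14)}.$$
We call them *non-tube*. Each has a distinguished element $z_0\neq0$, defined in §2. Write $B$ for the Killing form.

**Theorem A.**

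1. *Every element of a real simple Lie algebra $\mathfrak g$ is a bracket, unless $\mathfrak g$ is non-tube.*
2. *If $\mathfrak g$ is non-tube, the set of non-brackets is exactly $\Omega\cup(-\Omega)$, where*
$$\Omega=\{a\in\mathfrak g: B(a,gz_0)<0\text{ for all }g\in\operatorname{Int}\mathfrak g\}.$$
*This is a convex cone with nonempty interior.*
3. *In every real semisimple Lie algebra, every bracket is regular.*

For $\mathfrak{su}(p,q)$ with $p>q$, part 2 says that $a$ is a bracket exactly when its compression to some positive definite subspace of dimension $p-q$ has trace zero.

**Theorem B.** *Every connected semisimple Lie group $G$ with trivial centre has a conjugacy class $C$ with $C=C^{-1}$ and $C^2=G$. In particular, every element of $G$ is a commutator.*

This proves Đoković's conjecture, and also the real analogue of Thompson's conjecture on finite simple groups.

**Theorem C.** *Let $G$ be a connected semisimple Lie group, $\mathfrak g=\mathfrak k\oplus\mathfrak p$ a Cartan decomposition, and $K$ the analytic subgroup with Lie algebra $\mathfrak k$. The following are equivalent:*

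1. *every element of $G$ is a commutator;*
2. *every central element of $G$ is a commutator;*
3. *$Z(G)\subseteq[K,K]$.*

For example, these conditions hold whenever $K$ is semisimple, as for the nonlinear double cover of $\mathrm{SL}_n(\mathbb R)$, $n\ge3$. They hold for $\mathrm{Sp}_{2n}(\mathbb R)$ exactly when $n$ is even.

### An explicit non-bracket

Let $h(u,v)=u_1\bar v_1+u_2\bar v_2-u_3\bar v_3$, and put $a=i\operatorname{diag}(1,1,-2)\in\mathfrak{su}(2,1)$. For $x\in\mathfrak{su}(2,1)$, the characteristic polynomial of $x/i$ is a real cubic. So $xv=i\lambda v$ for some real $\lambda$ and some $v\ne0$. For every $y\in\mathfrak{su}(2,1)$,
$$h([x,y]v,v)=-h(yv,xv)-i\lambda h(yv,v)=0.$$
But $h(av,v)=i(|v_1|^2+|v_2|^2+2|v_3|^2)\neq0$. Hence $a$ is not a bracket.

Passing to a real closure gives the same example over every ordered field, including $\mathbb Q$. It also shows that the number of brackets needed can change under extension of scalars, which answers [BN, Question 41(a)].

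### Methods

Theorem A starts from the orthogonality criterion used in [HM, Ak]. For groups we adapt the idea of *Gauss decomposition with prescribed semisimple part*, due to Ellers and Gordeev [EG], using Tits's $\mu$-maps. In a non-split group we do not prescribe the whole middle factor. We prescribe it modulo the centre and a compact semisimple group, to which Gotô's argument then applies.

We use standard structure theory and the tables of restricted roots [He, Kn].

## 2. Notation and standard facts

For a noncompact simple $\mathfrak g$, fix a Cartan involution $\theta$, with $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $\mathfrak a\subseteq\mathfrak p$ be maximal abelian, and let $\mathfrak m$ be its centralizer in $\mathfrak k$. Let $\Sigma$ be the restricted root system, with root spaces $\mathfrak g_\alpha$ and simple roots $\alpha_1,\dots,\alpha_r$.

**Hermitian algebras** (see [KW, Mo]). The algebra $\mathfrak g$ is *Hermitian* if $\mathfrak k$ has nonzero centre. That centre is then $\mathbb Rz$, where $J=\operatorname{ad}z|_{\mathfrak p}$ satisfies $J^2=-1$. The following hold.

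**(H1)** $\Sigma$ has type $C_r$ (tube type) or $BC_r$ (non-tube). Its long roots $\pm\gamma_1,\dots,\pm\gamma_r$ have multiplicity one. We take $\alpha_i=(\gamma_i-\gamma_{i+1})/2$ for $i<r$, and $\alpha_r=\gamma_r$ or $\gamma_r/2$ respectively. The spaces $\mathfrak g_{\pm\gamma_j}$ generate commuting subalgebras $\mathfrak s_j\cong\mathfrak{sl}_2(\mathbb R)$, each centralized by $\mathfrak m$.

**(H2)** We have $z=z_0+z_1+\dots+z_r$, where $z_0\in\mathfrak m$ and $z_j=\frac12(e_j+\theta e_j)$ for an $\mathfrak{sl}_2$-triple $(e_j,h_j,-\theta e_j)$ with $e_j\in\mathfrak g_{\gamma_j}$. The element $z_0$ vanishes exactly in tube type. If $\mathfrak t_0$ is a Cartan subalgebra of $\mathfrak m$, then $\mathfrak t=\mathfrak t_0+\sum_{j\ge1}\mathbb Rz_j$ is a Cartan subalgebra of both $\mathfrak k$ and $\mathfrak g$.

**(H3)** In the non-tube case, $z_0$ centralizes $\mathfrak g_{\pm\alpha_i}$ for $i<r$. Its centralizer in $\mathfrak g$ is the direct sum of $\mathbb Rz_0$ and, respectively,
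$$\mathfrak{su}(q,q)\oplus\mathfrak{su}(p-q),\qquad \mathfrak{so}^*(4n),\qquad \mathfrak{so}(2,8).$$

**Gotô's argument** [Go]. Let $D$ be a compact connected semisimple group with maximal torus $T$. Let $c\in N_D(T)$ represent a Coxeter element. Since $c$ fixes no nonzero vector in $\operatorname{Lie}T$, the homomorphism $t\mapsto tct^{-1}c^{-1}$ maps $T$ onto $T$. Hence every element of $D$ is a commutator, and all elements of $Tc$ are conjugate.

All Coxeter elements are conjugate in the Weyl group, so the conjugacy class $C_D$ of $c$ is independent of all choices. It is therefore stable under automorphisms of $D$, and
$$C_D=C_D^{-1},\qquad C_D^2=D.\tag{2}$$

## 3. Proof of Theorem A

In a semisimple Lie algebra, $[x,\mathfrak g]$ is the orthogonal complement of the centralizer of $x$. Thus *$a$ is a regular bracket if and only if it is orthogonal to a Cartan subalgebra.*

We will repeatedly use the following consequence.

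**Reduction.** *Let $\mathfrak l\subseteq\mathfrak g$ be a reductive subalgebra containing a Cartan subalgebra of $\mathfrak g$, with $B|_{\mathfrak l}$ nondegenerate. If the orthogonal projection of $a$ to $\mathfrak l$ is a regular bracket in $[\mathfrak l,\mathfrak l]$, then $a$ is a regular bracket in $\mathfrak g$.*

Indeed, the projection lies in $[\mathfrak h,\mathfrak l]$ for a Cartan subalgebra $\mathfrak h$ of $\mathfrak l$. Then $a\perp\mathfrak h$, and $\mathfrak h$ is a Cartan subalgebra of $\mathfrak g$.

**Lemma 1.** *Every element of a real simple Lie algebra is a regular bracket, unless the algebra is non-tube.*

*Proof.* Outside the list (1), this is what the proofs in [Ak] give. For complex algebras one can use [Kr]: any two elements of the compact form are orthogonal to a common Cartan subalgebra. It remains to treat tube type and the orthogonal algebras.

Suppose $\mathfrak g$ has tube type. By the compact case, applied to $[\mathfrak k,\mathfrak k]$, we may conjugate $a$ so that it is orthogonal to $\mathfrak t\cap[\mathfrak k,\mathfrak k]=\mathfrak t\cap z^\perp$. This space contains $\mathfrak t_0$, because $z_0=0$. So the projection of $a$ to $\mathfrak l=\mathfrak t_0\oplus\bigoplus_j\mathfrak s_j$ lies in the split algebra $\bigoplus_j\mathfrak s_j$, and the Reduction applies.

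For $\mathfrak{so}(V)$, induct on $\dim V\ge3$. In dimensions 3 and 4 the algebra is compact, split or complex. Let $\dim V\ge5$, and choose a non-isotropic $v\in V$. The space $\{v,av\}^\perp$ has dimension greater than $\frac12\dim V$, so it contains a non-isotropic vector $u$. The plane $P$ spanned by $u,v$ is nondegenerate, and $a\perp\mathfrak{so}(P)$. Apply the Reduction to $\mathfrak{so}(P)\oplus\mathfrak{so}(P^\perp)$. ∎

**Lemma 2.** *Let $\mathfrak g$ be non-tube. Then $a$ is a regular bracket if and only if $a\notin\Omega\cup(-\Omega)$.*

*Proof.* Since $\operatorname{Int}\mathfrak g$ is connected, the second condition says that $a$ is orthogonal to some conjugate of $z_0$.

Suppose $a\perp z_0$, and let $\mathfrak l$ be the centralizer of $z_0$. By (H3), the projection of $a$ to $\mathfrak l$ lies in $[\mathfrak l,\mathfrak l]$, whose simple ideals are compact or of tube type. Lemma 1 and the Reduction show that $a$ is a regular bracket.

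For the converse, it suffices to show that every Cartan subalgebra $\mathfrak h$ contains a conjugate of $z_0$. After conjugation, $\mathfrak h=\mathfrak h_k\oplus\mathfrak h_p$ with $\mathfrak h_k\subseteq\mathfrak k$ and $\mathfrak h_p\subseteq\mathfrak a$. Then $\mathfrak h_k$ is maximal abelian in the centralizer of $\mathfrak h_p$ in $\mathfrak k$. This centralizer is a compact Lie algebra containing $z_0$. Hence $z_0$ is conjugate into $\mathfrak h_k$. ∎

**Lemma 3.** *If $\mathfrak g$ is non-tube, then $z\in\Omega$, and $\Omega$ has nonempty interior.*

*Proof.* Write $\langle\ ,\ \rangle=-B$, which is positive definite on $\mathfrak k$. We work in $\operatorname{Int}\mathfrak g=K\exp(\mathfrak a)K$.

The element $z'=z_1+\dots+z_r$ is conjugate in $\mathfrak g_{\mathbb C}$ to $\frac i2\sum_j h_j$. By (H1), the eigenvalues of the skew operator $\operatorname{ad}z'|_{\mathfrak p}$ therefore have modulus at most 1. For $P\in\mathfrak p$, the Cauchy–Schwarz inequality gives
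$$\langle z_0,[JP,P]\rangle=B([z_0,P],JP)=B(JP,JP)-B([z',P],JP)\ge0.$$
For $j\ge1$, the element $z_j$ is a positive multiple of $[Jh_j,h_j]$. Since $K$ commutes with $J$, it follows that $\langle z_j,kz_0\rangle\ge0$ for all $k\in K$.

Let $g=k'\exp(H)k$ with $H\in\mathfrak a$. The group $K$ fixes $z$, and the $\mathfrak k$-component of $\exp(-H)z$ is $z_0+\sum_j\cosh(\gamma_j(H))z_j$. Hence
$$\langle z,gz_0\rangle=\langle z,kz_0\rangle+\sum_{j\ge1}\bigl(\cosh\gamma_j(H)-1\bigr)\langle z_j,kz_0\rangle\ \ge\ \langle z,z_0\rangle=\langle z_0,z_0\rangle>0.$$
Thus $z\in\Omega$. The invariant convex cone $\Omega$ spans a nonzero ideal, so it spans $\mathfrak g$ and has interior points. ∎

By Lemmas 1–3, it only remains to prove part 3 of Theorem A. We induct on $\dim\mathfrak g$. We may assume that $\mathfrak g$ is simple and, by Lemma 1, non-tube. Let $a=[x,y]$.

*Case 1: $x$ and $y$ centralize a common nonzero element $c$.* By Jordan decomposition we may take $c$ semisimple or nilpotent.

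If $c$ is semisimple, let $\mathfrak l$ be its centralizer, which contains $x$ and $y$. If $c$ is nilpotent, its centralizer lies in the proper Jacobson–Morozov parabolic subalgebra $\mathfrak l\oplus\mathfrak u$, whose nilradical $\mathfrak u$ is orthogonal to the Levi factor $\mathfrak l$. In both situations, the projection of $a$ to $\mathfrak l$ is the bracket of the projections of $x$ and $y$. It is thus a bracket in $[\mathfrak l,\mathfrak l]$. Induction and the Reduction finish this case.

*Case 2: the common centralizer is zero.* Taking orthogonal complements gives $[x,\mathfrak g]+[y,\mathfrak g]=\mathfrak g$, as in [KMR]. So the bracket map is a submersion at $(x,y)$, and all elements near $a$ are brackets.

Suppose $a$ is not a regular bracket. By Lemma 2, after changing its sign we have $a\in\Omega$. Choose an interior point $b$ of $\Omega$. For small $\varepsilon>0$, the element $a+\varepsilon b$ is a bracket $[x',y']$ lying in the interior of $\Omega$. Perturbing $x'$ to a regular semisimple element gives a regular bracket in $\Omega$. This contradicts Lemma 2, and Theorem A is proved. ∎

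## 4. Gauss decomposition in real groups

In §§4–5, $G$ is connected and **simply connected**, with noncompact simple Lie algebra and centre $Z$. For group elements, $[x,y]=xyx^{-1}y^{-1}$.

Let $G=KAN$ be the Iwasawa decomposition, and put $\bar N=\theta N$. Let $M$ and $M^*$ be the centralizer and normalizer of $A$ in $K$. Then $Z\subseteq M$, and $W=M^*/M$ is the restricted Weyl group. The groups $K$ and $M$ may be noncompact, but
$$D=[M^0,M^0]$$
is compact, connected and semisimple (possibly trivial). It is normal in $M^*$.

We use these standard facts.

* $G$ is the union of the cells $NnAN$, for $n\in M^*$.
* Multiplication $\bar N\times M\times A\times N\to G$ is an open embedding with dense image.
* $NxN\cdot NyN=NxyN$ for $x,y\in M^*A$ whose lengths in $W$ add.

Call $a\in A$ *regular* if no root vanishes on $\log a$. For such $a$ and any $m\in M$, the operator $\operatorname{Ad}(ma)-1$ is invertible on the Lie algebras of $N$ and $\bar N$. Induction along their central series gives:
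$$\text{every element of }\bar Nma\text{ and of }maN\text{ is conjugate to }ma.\tag{3}$$

### Rank-one subgroups

Let $\mathfrak g_i$ be generated by $\mathfrak g_{\pm\alpha_i}$ and $\mathfrak g_{\pm2\alpha_i}$. It is $\theta$-stable and simple of real rank one, and the $\mathfrak g_i$ generate $\mathfrak g$. Let $G_i$ be its analytic subgroup, with corresponding subgroups $K_i,A_i,N_i,\bar N_i$ and $M_i=K_i\cap M$. The group $M$ normalizes each of them.

Choose an $\mathfrak{sl}_2$-triple $(X_i,H_i,-\theta X_i)$, with $X_i\in\mathfrak g_{2\alpha_i}$ if $2\alpha_i$ is a root and $X_i\in\mathfrak g_{\alpha_i}$ otherwise. Then
$$\sigma_i=\exp\tfrac\pi2(X_i+\theta X_i)\in K_i$$
represents the simple reflection $s_i\in W$. In the Hermitian case take $X_r=e_r$, so that $\sigma_r=\exp\pi z_r$.

By the Bruhat decomposition of $G_i$, each $v\in\bar N_i\setminus\{1\}$ lies in $N_i\,\mu(v)A_iN_i$ for a unique $\mu(v)\in M_i\sigma_i$, depending continuously on $v$. Put
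$$R_i=\mu(\bar N_i\setminus\{1\}).$$
This set is stable under conjugation by $M$. Conjugating $v$ by $b\in A_i$ fixes $\mu(v)$ and multiplies the $A_i$-component by $b^{-2}$. Therefore
$$N\mu aN\text{ meets }\bar N\quad\text{for all }\mu\in R_i,\ a\in A_i.\tag{4}$$

For $|t|<\pi$, the identity
$$\exp t(X_i+\theta X_i)=\exp\bigl(\tan\tfrac t2\,X_i\bigr)\exp(\sin t\,\theta X_i)\exp\bigl(\tan\tfrac t2\,X_i\bigr)$$
holds in $\mathrm{SL}_2(\mathbb R)$. By continuity it holds in the universal cover, and hence in $G$. Taking $t=\pm\pi/2$ gives
$$\sigma_i,\ \sigma_i^{-1}\in R_i.\tag{5}$$

**Lemma 4.** *Let $g\in G\setminus Z$. There are $n\in M^*$ and a reduced expression $s_{i_1}\cdots s_{i_k}$ for its image in $W$, involving every simple reflection, with the following property. For every $p\in R_{i_1}\cdots R_{i_k}$ and every $a\in A$, the element $g$ is conjugate to an element of*
$$\bar N\,(p^{-1}n)\,a\,N.$$

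Note that $p^{-1}n\in M$.

*Proof.* Let $Q$ be a proper standard parabolic subgroup. The intersection of its conjugates is a proper closed normal subgroup, hence central. So $\{h:hgh^{-1}\in Q\}$ is a proper analytic subset of $G$. There are finitely many $Q$, so some conjugate of $g$ lies in none of them. We may therefore assume $g\in Nna_0N$, where $a_0\in A$ and a reduced expression $s_{i_1}\cdots s_{i_k}$ for $n$ involves every simple reflection.

Write $p=\mu_1\cdots\mu_k$ with $\mu_j\in R_{i_j}$, and take any $a_j\in A_{i_j}$. By (4) and the multiplication rule for cells, $N\mu_1a_1\cdots\mu_ka_kN$ meets $\bar N$.

Now $\mu_1a_1\cdots\mu_ka_k=pb$, where $\log b$ ranges over the span of the coroots of
$$\beta_j=s_{i_k}\cdots s_{i_{j+1}}\alpha_{i_j}\qquad(1\le j\le k).$$
The root $\beta_j$ is congruent to $\alpha_{i_j}$ modulo the span of the later $\alpha_{i_l}$. So the $\beta_j$ span $\mathfrak a^*$. Thus $NpbN$ meets $\bar N$ for every $b\in A$.

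Take $b=a_0a^{-1}$ and $v\in\bar N\cap NpbN$, and put $m=p^{-1}n$. Since $ma$ normalizes $N$,
$$g\in Npb\,maN=Nv\,maN.$$
Conjugation by an element of $N$ moves $g$ into $v\,maN$. ∎

## 5. Controlling the middle factor

**Lemma 5.** $M=M_1\cdots M_r$.

*Proof.* Each $M_i$ is normal in $M$, so $M'=M_1\cdots M_r$ is a subgroup.

Suppose $X\in\mathfrak m$ is orthogonal to every $\operatorname{Lie}M_i$. Then $X\perp\mathfrak g_i$, so $B([X,\mathfrak g_i],\mathfrak g_i)=0$. As $X$ normalizes $\mathfrak g_i$, it centralizes $\mathfrak g_i$. This holds for all $i$, so $X=0$. Hence $M'$ is open in $M$.

Write $\bar N=\bar N^{(i)}\bar N_i$, where $\bar N^{(i)}$ corresponds to the negative roots not proportional to $\alpha_i$. The group $G_i$ normalizes $\bar N^{(i)}$, and $\bar N_iM_iA_iN_i$ is dense in $G_i$. So the closure of $\bar NM'AN$ is stable under left multiplication by each $G_i$, and therefore equals $G$. For any $m\in M$, the open set $\bar NmM'AN$ must then meet $\bar NM'AN$. This forces $m\in M'$. ∎

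Let $I=\{i:\mathfrak g_i\cong\mathfrak{sl}_2(\mathbb R)\}$, and let $E$ be generated by the elements $\varepsilon_i=\sigma_i^4$ for $i\in I$. Since $\operatorname{Ad}\sigma_i^4=1$, we have $E\subseteq Z$.

By the tables, $\mathfrak g_i\cong\mathfrak{su}(n,1)$ with $n\ge2$ occurs exactly when $\mathfrak g$ is non-tube and $i=r$. Call that index *exceptional*.

**Lemma 6.** *If $i\notin I$, then $M_i$ is connected. If $i$ is not exceptional, then $DE\,R_i=DE\,M_i\sigma_i$.*

*Proof.* For $i\notin I$, the quotient $K_i/M_i$ is a sphere of dimension at least 2, so $M_i$ is connected. The second assertion has three cases.

* If $\mathfrak g_i\cong\mathfrak{sl}_2(\mathbb R)$, then $M_i=\langle\sigma_i^2\rangle$, and (5) applies.
* If $\mathfrak g_i\cong\mathfrak{sl}_2(\mathbb C)$, then $M_i$ is a circle inverted by $\sigma_i$. The elements $m\sigma_im^{-1}=m^2\sigma_i$, for $m\in M_i$, lie in $R_i$ and exhaust $M_i\sigma_i$.
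* Otherwise $\mathfrak g_i$ is $\mathfrak{so}(n,1)$ with $n\ge4$, $\mathfrak{sp}(n,1)$, or $\mathfrak f_{4(-20)}$. Then $M_i$ is connected and semisimple, so $M_i\subseteq D$. ∎

For the exceptional index we need a different argument. When $\mathfrak g$ is Hermitian, the simply connected group $K$ is $\mathbb R\times[K,K]$. Let $\rho:K\to\mathbb R$ be the homomorphism with
$$d\rho(X)=B(X,z)/B(z_r,z).$$
Its kernel is $[K,K]$, and $\rho(\sigma_r)=\pi$.

**Lemma 7.** *Let $\mathfrak g$ be Hermitian.*

1. *$\sigma_r$ centralizes $M$, and $\rho(K_i)=0$ for $i<r$.*
2. *$M\cap[K,K]=DM_1\cdots M_{r-1}$.*
3. *If $\mathfrak g$ is non-tube, then $\rho(R_r)+\rho(Z)=\mathbb R$.*

*Proof.* (1) The group $M$ fixes $z$ and preserves the root spaces. So it fixes $z_r$ and commutes with $\sigma_r$.

Let $i<r$. The elements $z_1,\dots,z_r$ are orthogonal to $\mathfrak g_i$ by the root decomposition. The element $z_0$ centralizes the perfect algebra $\mathfrak g_i$, so it is orthogonal to it too. Thus $z\perp\mathfrak g_i$.

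(2) By Lemma 5 and part 1, it suffices to show that $M_r\cap\ker\rho\subseteq D$. In tube type, $\rho$ is injective on $M_r=\langle\sigma_r^2\rangle$.

In the non-tube case, $M_r$ is connected with Lie algebra $\mathfrak u(n-1)$. So it is the product of a one-parameter group and a subgroup of $D$. Since $d\rho(z_0)\ne0$, the map $\rho$ is nontrivial on $M$, and hence on $M_r$. It is therefore injective on that one-parameter group, as required.

(3) The space $\bar N_r\setminus\{1\}$ is connected, because $\dim\bar N_r\ge3$. By (5), $\rho(R_r)\supseteq[-\pi,\pi]$. It now suffices to find $\zeta\in Z$ with $0<\rho(\zeta)\le2\pi$.

Consider the roots of $(\mathfrak g_{\mathbb C},\mathfrak t_{\mathbb C})$, and put $\omega(Y)=\frac12d\rho(iY)$ for $Y\in i\mathfrak t$. We have $2z_r=i\beta^\vee$ for a root $\beta$ with $\beta(z)=i$, so $\omega(\beta^\vee)=1$. All roots have the same length, since $\mathfrak g_{\mathbb C}$ has type $A$, $D$ or $E_6$. Hence, for every root $\delta$,
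$$\omega(\delta^\vee)=\delta(z)/i\in\{0,\pm1\}.$$
Thus $\omega$ is a nonzero minuscule weight, and so is not in the root lattice. Consequently there is $Y\in i\mathfrak t$ on which all roots take integer values, but with $\omega(Y)\notin\mathbb Z$. After adding an integer multiple of $\beta^\vee$ and possibly changing sign, $0<\omega(Y)\le\frac12$. Then $\zeta=\exp(2\pi iY)$ is central, and $\rho(\zeta)=4\pi\omega(Y)\in(0,2\pi]$. ∎

We can now prove the main technical result.

**Proposition 8.** *Let $g\in G\setminus Z$. There are $d\in D$ and $\zeta\in Z$ such that, for every $a\in A$, the element $g$ is conjugate to an element of $\bar N\,d\zeta a\,N$. Unless $\mathfrak g$ is non-tube, one can take $\zeta\in E$.*

*Proof.* Take $n$ and $i_1,\dots,i_k$ from Lemma 4. We must choose $\mu_j\in R_{i_j}$ so that $(\mu_1\cdots\mu_k)^{-1}n$ lies in $DZ$, or in $DE$ if there is no exceptional index.

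For a set $S$ of non-exceptional indices, put $M_S=DE\prod_{i\in S}M_i$. This group is normal in $M$. It is normalized by $\sigma_i$ for $i\in S$, because $[\sigma_i,M]\subseteq K_i\cap M=M_i$. By Lemma 7(1), it is also normalized by $\sigma_i$ for exceptional $i$.

Fix values of the factors $\mu_j$ with exceptional index, and let the others vary. Let $\mathcal P_l$ be the resulting set of products $\mu_1\cdots\mu_l$. Let $S_l$ be the set of non-exceptional indices among $i_1,\dots,i_l$. We claim that
$$\mathcal P_l\,DE=M_{S_l}\,p\qquad\text{for every }p\in\mathcal P_l.\tag{6}$$
This is clear for $l=0$, and is preserved on appending a fixed factor. Suppose it holds for $l$, and that $i=i_{l+1}$ is not exceptional. The element $p$ normalizes both $M_{S_l}$ and $M_{S_{l+1}}$. By Lemma 6,
$$\mathcal P_{l+1}DE=M_{S_l}\,pR_i=p\,M_{S_l}M_i\sigma_i=M_{S_{l+1}}\,p\sigma_i.$$
This proves (6).

If there is no exceptional index, Lemma 5 gives $M_{S_k}=M$. Then $n\in\mathcal P_kDE$, as required.

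Otherwise, $\rho$ is constant on $\mathcal P_k$ by Lemma 7(1). The index $r$ occurs in the word. So by Lemma 7(3), we can choose the fixed factors and $\zeta\in Z$ to make this constant equal to $\rho(n\zeta^{-1})$. For $p\in\mathcal P_k$, Lemma 7(2) then gives
$$n\zeta^{-1}p^{-1}\in M\cap[K,K]\subseteq M_{S_k}.$$
By (6), $n\in\mathcal P_kDZ$. ∎

The next two lemmas are needed only for Theorem C.

**Lemma 9.** *If $\mathfrak g$ is not Hermitian, every element of $DE$ is a commutator in $M$.*

*Proof.* If $I$ is empty, this is Gotô's theorem. Otherwise the tables show that $\Sigma$ is reduced. Put $m_j=\sigma_j^2\in M$ for all $j$.

For $i\in I$, the group $M$ acts on the line $\mathfrak g_{\alpha_i}$ by a character $\chi_i:M\to\{\pm1\}$. For $x\in M$ we have $xm_ix^{-1}=m_i^{\chi_i(x)}$. Hence
$$[m_i,x]=\begin{cases}\varepsilon_i&\text{if }\chi_i(x)=-1,\\ 1&\text{if }\chi_i(x)=1,\end{cases}\qquad\text{and}\qquad \chi_i(m_j)=(-1)^{\langle\alpha_i,\alpha_j^\vee\rangle}.\tag{7}$$
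So $F=\langle m_i:i\in I\rangle$ centralizes $M^0$. By Lemmas 5 and 6, $M=FM^0$.

The integers $\langle\alpha_i,\alpha_j^\vee\rangle$ are even for all $j$ only when $\alpha_i$ is the long simple root in type $C_r$, $r\ge1$. By the tables, an algebra of type $C_r$ whose long roots have multiplicity one is Hermitian. Thus every $\chi_i$ is nontrivial, and $\chi_i(f_i)=-1$ for some $f_i\in F$. Then $\varepsilon_i=[m_i,f_i]$. Also $f_i$ inverts the central element $\varepsilon_i$, so $\varepsilon_i^2=1$.

Multiplicities depend only on root length, so $I$ is a connected subdiagram of the Dynkin diagram. For adjacent $i,j\in I$, compare $[m_i,m_j]$ and $[m_j,m_i]$ using (7). Across a single or triple bond we get $\varepsilon_i=\varepsilon_j$. Across a double bond, with $\alpha_i$ short, we get $\varepsilon_i=1$. There is at most one double bond, so $E=\{1,\varepsilon_i\}$ for some $i\in I$.

Finally, write $d\in D$ as $[x,y]$ with $x,y\in D$. Since $F$ centralizes $D$, we have $\varepsilon_id=[m_ix,f_iy]$. ∎

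**Lemma 10.** *If $\mathfrak g$ is Hermitian, every element of $M\cap[K,K]$ equals $[x,w]$ for some $x\in M$ and $w\in M^*$.*

*Proof.* We use Lemma 7(2). The roots $\alpha_1,\dots,\alpha_{r-1}$ have a common multiplicity. If $r=1$, or if this multiplicity is at least 3, then $M\cap[K,K]=D$, and Gotô's theorem applies.

If the multiplicity is 2, then $\mathfrak g=\mathfrak{su}(p,q)$, and $\mathfrak g_1,\dots,\mathfrak g_{r-1}$ generate a copy of $\mathfrak{sl}_r(\mathbb C)$. The group $T=M_1\cdots M_{r-1}$ is a maximal torus of the corresponding compact subgroup $U$, with Coxeter element $c=\sigma_1\cdots\sigma_{r-1}$. The group $D$ acts trivially on the two-dimensional root spaces, being compact, connected and semisimple. So it centralizes $U$. By Gotô's argument, every element of $TD$ has the form $[t,c][x,y]=[tx,cy]$, with $t\in T$ and $x,y\in D$.

If the multiplicity is 1, then $\mathfrak g=\mathfrak{sp}_{2r}(\mathbb R)$. Here $K$ covers $\mathrm U(r)$, and $[K,K]$ maps isomorphically onto $\mathrm{SU}(r)$. The group $M$ is the preimage of the diagonal sign matrices, and $M^*$ contains the preimage of the permutation matrices. Every diagonal sign matrix of determinant 1 is the commutator of a diagonal sign matrix with an $r$-cycle. Lifting these two matrices to $K$ proves the claim. ∎

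## 6. Proofs of Theorems B and C

### Proof of Theorem B

A connected semisimple group with trivial centre is a direct product of simple ones, and (2) handles the compact factors. So consider $G/Z$, with $G$ as in §4.

Let $a_0=\exp H$, where $\alpha_i(H)=1$ for all $i$. This element is regular. Since $D$ centralizes $a_0$, the set $C_Da_0$ lies in a single conjugacy class $C$ of $G$. A representative of the longest element of $W$ inverts $a_0$ and preserves $C_D=C_D^{-1}$. Hence $C=C^{-1}$, and $1\in C^2$.

Let $g\notin Z$. By Proposition 8, there is $\zeta\in Z$ such that $g\zeta^{-1}$ is conjugate to $v\,d\,a_0^2\,u$, with $v\in\bar N$, $d\in D$ and $u\in N$. By (2), $d=xy$ with $x,y\in C_D$. By (3),
$$v\,d\,a_0^2\,u=(v\,xa_0)(ya_0\,u)\in C^2.$$
So the square of the image of $C$ is all of $G/Z$. Since $C=C^{-1}$, every element of $C^2$ is a commutator. ∎

### Proof of Theorem C

The implication (1)⇒(2) is trivial.

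**(2)⇒(3).** Suppose $[x,y]$ is central, so that $\operatorname{Ad}x$ and $\operatorname{Ad}y$ commute. The real Jordan decomposition gives $x=x'\exp X$, where $\operatorname{Ad}x'$ is elliptic and $X\in\mathfrak g$ is fixed by every automorphism commuting with $\operatorname{Ad}x$. Write $y=y'\exp Y$ in the same way.

The elements $\exp X$ and $\exp Y$ commute with $x$, with $y$, and with each other. Hence $[x,y]=[x',y']$. The commuting elliptic elements $\operatorname{Ad}x'$ and $\operatorname{Ad}y'$ generate a relatively compact group. As $K$ is the full preimage of a maximal compact subgroup of $\operatorname{Ad}G$, we can conjugate $x'$ and $y'$ simultaneously into $K$. This fixes the central element $[x,y]$, which therefore lies in $[K,K]$.

**(3)⇒(1).** First let $G$ be any simply connected semisimple group, with centre $Z$, and put $Z_c=Z\cap[K,K]$. We claim:

$(*)$ *For every $g\in G$ there is $\eta\in Z$ such that all elements of $g\eta Z_c$ are commutators.*

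It suffices to treat simple factors, and compact factors are covered by Gotô's theorem. So let $G$ be as in §4. If $g\in Z$, take $\eta=g^{-1}$ and apply Gotô's theorem to the compact semisimple group $[K,K]$.

For noncentral elements we use the following observation. Suppose $m=[x,w]$ with $x\in M$ and $w\in M^*$. Suppose also that, for every $a\in A$, the element $h\in G$ is conjugate into $\bar NmaN$. Then $h$ is a commutator.

To see this, choose a regular $b\in A$, and put $l=xb$ and $l'=wl^{-1}w^{-1}$. Then $ll'=ma$, where $a=[b,w]\in A$. So $h$ is conjugate to an element $(vl)(l'u)$ with $v\in\bar N$ and $u\in N$. By (3), this is a conjugate of $l$ times a conjugate of $l^{-1}$, and hence a commutator.

If $\mathfrak g$ is not Hermitian, the observation, Proposition 8 and Lemma 9 show that every noncentral element is a commutator. So $(*)$ holds with $\eta=1$.

If $\mathfrak g$ is Hermitian, take $d$ and $\zeta$ from Proposition 8, and put $\eta=\zeta^{-1}$. For $c\in Z_c$ and every $a\in A$, the element $g\eta c$ is conjugate into $\bar N\,dc\,a\,N$. Since $dc\in M\cap[K,K]$, Lemma 10 and the observation show that $g\eta c$ is a commutator. This proves $(*)$.

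Now write the group in Theorem C as $G/\Gamma$, with $G$ simply connected and $\Gamma\subseteq Z$. Condition (3) says that $Z\subseteq\Gamma[K,K]$, that is, $Z=\Gamma Z_c$. So the coset $g\eta Z_c$ in $(*)$ meets $g\Gamma$. Every element of $G/\Gamma$ is therefore the image of a commutator. ∎
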